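\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\tQ}{\widetilde Q}
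\newcommand{\tPsi}{\widetilde\Psi}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}
\newcommand{\cor}[1]{\Big\langle\!\!\Big\langle #1\Big\rangle\!\!\Big\rangle}

\title{Birational minimal models have the same Gromov--Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that birational projective Calabi--Yau manifolds have isomorphic big quantum cohomology rings and quantum connections, after analytic continuation over a common field of Novikov series. More generally, the Gromov--Witten theories of birational smooth minimal models over any projective base agree in all genera up to a Givental transformation. For an arbitrary flop between smooth varieties the continuation is complex analytic. The proof finds both theories inside one eigenspace of a shift operator on a birational cobordism. An example shows that the Givental transformation cannot be replaced by a linear map on cohomology.
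\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is motivated by the question below.
\begin{question*}
How much of the Gromov--Witten theory of a minimal model depends only on its birational class?
\end{question*}
We work over $\C$. A \emph{minimal model over a projective variety $B$} is a smooth projective variety $X$ with a morphism $f:X\to B$ such that $K_X$ has non-negative degree on every curve contracted by $f$. Calabi--Yau manifolds (smooth projective varieties with $c_1=0$) are minimal models over a point. The two sides of a flop, or any two projective crepant resolutions of $B$, are minimal models over $B$. Two minimal models which are birational over $B$ are isomorphic in codimension one, and their canonical divisors have the same pullback to a common resolution \cite[Section 3.8]{KM}. Their cohomology rings can differ, and quantum corrections are expected to repair this.

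\begin{conjecture}[\cite{Ruan}, \cite{Wang}]\label{conj}
Birational smooth minimal models, and in particular birational Calabi--Yau manifolds, have isomorphic big quantum cohomology rings after analytic continuation in the Novikov variables.
\end{conjecture}

The conjecture is known for threefolds \cite{LR}, for ordinary flops \cite{LLW,LLQW,GYY}, and for wall crossings of toric varieties and, on ambient cohomology, of complete intersections in them \cite{CIJ}. Simple flops have been treated in all genera \cite{ILLW,CT}. All of these results depend on knowing the structure of the birational map. For an arbitrary birational map of Calabi--Yau manifolds, McLean \cite{McLean} used Floer theory to show that the two \emph{small} quantum cohomology algebras come from one algebra over a common Novikov ring. He left open the big quantum product, the comparison of individual generating functions, and higher genus. Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} relate the quantum connections of such manifolds through a chain of local isomorphisms along a weak factorization, and they deduce the equality of Hodge numbers.

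We now fix the notation needed for our results. Let $X$ and $X'$ be minimal models of dimension $n$ which are birational over $B$, and let $\omega$ and $\omega'$ be classes of ample line bundles on $X$ and $X'$. Strict transform identifies divisor classes, and hence identifies $N:=N_1(X)_\Q$ with $N_1(X')_\Q$. Let $N_0\subset N$ be the subspace annihilated by $K_X$ and by all divisors pulled back from $B$. In the Calabi--Yau case $N_0=N$, and $\omega,\omega'$ are linearly independent unless the birational map is an isomorphism. In general, if $\omega,\omega'$ are dependent on $N_0$, we add one or two dummy basis vectors to $N_0$ and $N$, and we extend $\omega,\omega'$ so that they become independent on $N_0$. Let $\Gamma\subset N$ be a lattice containing all curve classes of $X$ and $X'$, and put $\Gamma_0=\Gamma\cap N_0$. Following \cite{McLean}, define
\begin{align*}
\Lambda^\omega&=\Big\{\sum_i b_iQ^{d_i}\ :\ b_i\in\C,\ d_i\in\Gamma_0,\ \omega\cdot d_i\to\infty\Big\},\\
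\Lambda^{\omega,\omega'}&=\Big\{\sum_i b_iQ^{d_i}\ :\ b_i\in\C,\ d_i\in\Gamma_0,\ \min(\omega\cdot d_i,\omega'\cdot d_i)\to\infty\Big\},
\end{align*}
and define $\Lambda^{\omega'}$ similarly. Let $\F_\omega$, $\F_{\omega'}$ and $\F$ be the fraction fields of $\Lambda^\omega$, $\Lambda^{\omega'}$ and $\Lambda^{\omega,\omega'}$. An element of $\F$ is a non-archimedean meromorphic function over the segment from $\omega$ to $\omega'$. Its images in $\F_\omega$ and $\F_{\omega'}$ are therefore analytic continuations of each other.

\begin{theorem}\label{thm:cy}
Let $X$ and $X'$ be birational Calabi--Yau manifolds. For a suitable lattice $\Gamma$ there are a graded $\F\ps{t}$-algebra $Z$, where $t$ is a set of $\dim H^*(X)$ graded variables, invertible graded changes of variables $\tau(t)$ over $\F_\omega$ and $\tau'(t)$ over $\F_{\omega'}$ which vanish at $t=0$, and isomorphisms of graded algebras
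\[
Z\otimes_{\F\ps t}\F_\omega\ps t\cong QH^*_{\tau(t)}(X;\F_\omega),\qquad
Z\otimes_{\F\ps t}\F_{\omega'}\ps t\cong QH^*_{\tau'(t)}(X';\F_{\omega'}),
\]
where $QH^*_\tau$ is big quantum cohomology. There is also a graded $\F[z]\ps t$-module with flat connection and pairing which becomes the pullback by $\tau$ of the big quantum $D$-module of $X$ over $\F_\omega$, and the pullback by $\tau'$ of that of $X'$ over $\F_{\omega'}$.
\end{theorem}

This is a consequence of a statement for all minimal models and all genera. Let $\star$ be the part of the small quantum product which counts curves with class in $N_0$. For $\eta\in N^*$ let $\partial_\eta Q^d=(\eta\cdot d)Q^d$ and $\nabla^X_\eta=\partial_\eta+z^{-1}\eta\,\star$. Let $\cA_X$ be the all genus ancestor potential of $X$ relative to $B$ (Definition \ref{def:anc}). It involves all curve classes, it is equivalent to the descendant potential, and for Calabi--Yau manifolds it is the usual ancestor potential. Each of its correlators is a sum, over cosets $d+\Gamma_0$, of $Q^d$ times a \emph{coefficient} in $\F_\omega$. An \emph{isometry} is a $z$-linear isomorphism preserving the pairing $(a(-z),b(z))$. Isometries act on potentials by Givental's formula (Definition \ref{def:action}).

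\begin{theorem}\label{thm:main}
Let $X$ and $X'$ be minimal models which are birational over $B$. For a suitable lattice $\Gamma$ there are a graded $\F$-vector space $V$ with a pairing and a vector $1$, a flat connection $\nabla_\eta$ on $V[z^{\pm1}]$, a potential $\cA$ on $V$ with coefficients in $\F$, and degree preserving isometries
\[
R:H^*(X;\F_\omega)[z]\to V\otimes\F_\omega[z],\qquad R':H^*(X';\F_{\omega'})[z]\to V\otimes\F_{\omega'}[z]
\]
sending $1$ to $1$, such that
\[
R\nabla^X_\eta R^{-1}=\nabla_\eta=R'\nabla^{X'}_\eta R'^{-1},\qquad R\cA_X=\cA=R'\cA_{X'}.
\]
The conclusions of Theorem \ref{thm:cy} also hold for $X$ and $X'$, once the Novikov variables $Q_+$ of curves outside $N_0$ are adjoined as formal variables. In this case $\tau(0)$ and $\tau'(0)$ vanish modulo $Q_+$.
\end{theorem}

For a flop we can remove the dummy variable and prove convergence. Let $M_X$ be the fundamental solution of $\nabla^X$, defined in (\ref{eq:M}).

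\begin{theorem}\label{thm:flop}
Suppose in addition that $N_0$ (without dummy vectors) is spanned by a class $\gamma$ which is effective on $X$, and that $-\gamma$ is effective on $X'$. This holds for every flop of an extremal ray between smooth projective varieties. Put $q=Q^\gamma$ and choose a divisor class $p$ with $p\cdot\gamma=1$. Then $M_X$ and each coefficient of $\cA_X$ converge near $q=0$, and $M_{X'}$ and each coefficient of $\cA_{X'}$ converge near $q=\infty$. There are a path from $0$ to $\infty$, along which they all continue meromorphically, and a constant degree preserving isometry $\mathbb U:H^*(X)[z^{\pm1}]\to H^*(X')[z^{\pm1}]$ such that
\[
R(q):=M_{X'}^{-1}\,q^{-p/z}\,\mathbb U\,q^{p/z}\,M_X
\]
is polynomial in $z$ and satisfies $R(q)\cA_X=\cA_{X'}$.
\end{theorem}

Theorems \ref{thm:main} and \ref{thm:flop} have the shape proposed for crepant transformations in \cite{CIT,CR}. Conjecture \ref{conj} is often read more strictly, as asking for a constant linear map $H^*(X)\to H^*(X')$ which matches the three point functions \cite{Wang,LLW}. Subsection \ref{sub:example} shows that this reading is false, already for a flop of smooth fivefolds. The analogous failure for orbifolds was found in \cite{CIT}.

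We list what we do not prove. Convergence of quantum cohomology is unknown in general, so outside Theorem \ref{thm:flop} the continuation is non-archimedean. We do not treat $K$-equivalent varieties which are not minimal over a common base, and we do not relate $\mathbb U$ to a derived equivalence. At $t=0$, Theorem \ref{thm:cy} gives the theorem of \cite{McLean} with complex coefficients, but only after allowing denominators and roots of Novikov variables. McLean's theorem needs neither, and it holds in every characteristic.

Our theorems do identify specific enumerative series. Here is the simplest case.

\begin{corollary}
Let $X$ and $X'$ be birational Calabi--Yau $n$-folds and let $\eta_1,\dots,\eta_n$ be divisor classes. The Yukawa couplings $\int_X\eta_1\star\dots\star\eta_n$ and $\int_{X'}\eta_1\star\dots\star\eta_n$ are expansions of the same element of $\F$.
\end{corollary}
\begin{proof}
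For degree reasons the first is $(1,z\nabla^X_{\eta_1}\cdots z\nabla^X_{\eta_n}1)$. By Theorem \ref{thm:main} this equals $(1,z\nabla_{\eta_1}\cdots z\nabla_{\eta_n}1)\in\F$, and so does the second.
\end{proof}

\subsection{Example}\label{sub:example}

Let $Y$ be the Lagrangian Grassmannian $LG(2,4)$, let $S$ be its tautological bundle, and put $E=S\otimes\det S$ and $X=\PP(E\oplus\cO)$. Contracting the zero section $Y$ gives a cone over the flag variety of $Sp_4$. This cone has a second small resolution $X'$, with exceptional locus $\PP^3$. The map $X\dashrightarrow X'$ is Abuaf's flop \cite{Segal}. Let $\gamma$ be the class of a line in $Y$ and choose $\alpha\in H^6(X)$ with $\int_Y\alpha=1$. We show in Appendix A that
\begin{equation}\label{eq:apery}
\sum_{d\ge1}\langle p,p,\alpha\rangle_{0,3,d\gamma}\,q^d=\frac{(2+q)\varpi(-q)-2}{5},\qquad
\varpi(t)=\sum_{d\geq 0}\sum_{k=0}^d\binom dk^2\binom{d+k}k t^d,
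\end{equation}
and that every analytic continuation of this function to a punctured neighborhood of $q=\infty$ is multivalued. The three point functions of $X'$ in the flopped classes are power series in $q^{-1}$. Hence no constant linear map matches the three point functions of $X$ and $X'$ after continuation in $q$. The same series occurs for Calabi--Yau fivefolds, namely the double covers of $X$ and $X'$ branched along a general member of $|-2K|$.

\subsection{Sketch of Proof}

The proof of Theorem \ref{thm:main} has four parts.

\emph{Part (1).} We build a smooth projective variety $W$ with a $\C^*$-action in which $X$ and $X'$ are fixed divisors, joined by a general orbit $\ell$ (Section \ref{sec:cob}). Virtual localization writes the equivariant potential of $W$ as a Givental transform of a sum over the fixed components (Section \ref{sec:loc}).

\emph{Part (2).} The equivariant quantum cohomology of $\ell\cong\PP^1$ is $\C[x,y]$, where $y-x$ is the equivariant parameter and $xy$ is the Novikov variable. We specialize the coefficients of $W$ so that they lie in $\F[s^{\pm1}]$, where $s$ only records degrees. The splitting into fixed components then makes sense in two ways: over $\F_\omega$, where $x$ is small, and over $\F_{\omega'}$, where $y$ is small.

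\emph{Part (3).} Minimality forces the Seidel operator of $W$ to have the single eigenvalue $y$ on the summand of $X$ over $\F_\omega$, and also on the summand of $X'$ over $\F_{\omega'}$. So the two summands are the same generalized eigenspace, and this eigenspace is defined over $\F$ (Section \ref{sec:summand}).

\emph{Part (4).} The summand carries the theory of $X$ with a bulk deformation in $H^{\geq4}(X)$. This deformation disappears as $s\to0$, and we check that the limit can be taken over $\F$.

The cobordism is of the kind introduced in \cite{Tha,Wlo}. The idea of comparing quantum cohomologies through shift operators on such a space is due to Iritani \cite{Ir2}, and was developed in \cite{GYY}. Splitting by eigenvalues is central to \cite{KKPY}. Our localization argument follows \cite{Gi1,CGT}; for general torus actions in genus zero see \cite{FL}. The new point is that the two ends of the cobordism can be compared directly, with no information about the fixed components between them.

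\subsection{Notation}\label{sub:notation}
\begin{itemize}[leftmargin=*]
\item $T=\C^*$ and $H^*_T(\mathrm{pt})=\C[\lambda]$. We set $\deg z=\deg\lambda=2$, $\deg s=-2$ and $\deg Q^d=-2K\cdot d$. Completions are taken in the graded sense, and Koszul signs are understood.
\item $[\,\cdot\,]_+$ discards negative powers of $z$ (and of $w$, if present).
\item Fix an ample Cartier divisor $H_B$ on $B$. By the cone theorem, $K_X+(n+1)f^*H_B$ is nef. Put $A=K_X+(n+2)f^*H_B$ and call $A\cdot d$ the \emph{level} of $d$. Effective classes have non-negative level, those of level zero lie in $N_0$, and those of a given level lie in finitely many cosets of $N_0$. The same holds on $X'$.
\item For a ring $k\supset\C[\Gamma_0]$, $k\ps{Q_+}$ consists of the sums $\sum b_dQ^d$, $b_d\in k$, over the trivial coset of $\Gamma_0$ and finitely many cosets of each positive level.
\end{itemize}

\section{Relative Ancestor Potentials}

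In this section $Y$ is a smooth projective variety with a nef divisor $A$, which defines the level of a curve class. The Gromov--Witten theory of $Y$ may be equivariant, or twisted as in \cite{CG}. We write a descendant insertion as a series in $z=-\psi$.

\subsection{Genus Zero.}
Let $\phi_\alpha,\phi^\alpha$ be dual bases of the cohomology and let $\Omega=\sum\phi_\alpha\otimes\phi^\alpha$. Write $\langle\!\langle\cdots\rangle\!\rangle_t$ for the sum of the descendant correlators of genus zero and \emph{level zero} with $k\geq0$ further insertions of $t(z)$, weighted by $1/k!$. For a cohomology class $\tau$ put
\begin{equation}\label{eq:M}
M_Y(\tau)a=a+\sum\cor{a,\frac{\phi^\alpha}{z-\psi}}_\tau\phi_\alpha,\qquad M_Y=M_Y(0).
\end{equation}
Let $\mathbf M_Y(\tau)$ be the same sum over all levels. Both operators are isometries. Let $\delta$ be a derivation of the coefficients with $\delta Q^d=(\bar\delta\cdot d)Q^d$ for a divisor class $\bar\delta$, and let $\star_\tau$ be the level zero quantum product. Then
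\begin{equation}\label{eq:qde}
M_Y(\tau)\nabla_\delta=(\delta+z^{-1}\bar\delta)M_Y(\tau),\qquad \nabla_\delta:=\delta+z^{-1}(\bar\delta+\delta\tau)\star_\tau,
\end{equation}
and likewise for $\mathbf M_Y$ and the full product.

We use the standard description of Givental's cone \cite{Gi2,CG}. If $t(z)$ is topologically nilpotent, there is a unique topologically nilpotent class $\sigma$ such that $\bar t:=[M^{-1}(t-\sigma)]_+$ is divisible by $z$, where $M=M_Y(\sigma)$. Moreover:
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} $z+t+\sum\cor{\frac{\phi^\alpha}{z-\psi}}_t\phi_\alpha=M(z+\bar t\,)$,
\item\label{G2} $a+\sum\cor{a,\frac{\phi^\alpha}{z-\psi}}_t\phi_\alpha=M[M^{-1}a]_+$ for any insertion $a=a(z)$,
\item\label{G3} $\frac{\Omega}{z+w}+\sum\cor{\frac{\phi^\alpha}{z-\psi},\frac{\phi^\beta}{w-\psi}}_t\phi_\alpha\otimes\phi_\beta=\frac{(M(z)\otimes M(w))\Omega}{z+w}$.
\end{enumerate}

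\subsection{Potentials.}

\begin{defn}\label{def:anc}
A \emph{potential} on a graded module $H$ with a pairing is a collection of symmetric multilinear forms $\langle a_1,\dots,a_m\rangle_g$ on $H[z]$, for $g\geq0$ and $m\geq1$, with values in a Novikov ring, and with no level zero term when $g=0$ and $m\leq2$. It is \emph{tame} if, for fixed $g$, $m$ and level, these forms vanish once the total power of $z$ is large.

Take a stable map with $m+k$ marked points, and assume that it has positive level or that $2g-2+m>0$. Forget the last $k$ points, and repeatedly contract rational components of level zero with fewer than three special points. This \emph{$A$-stabilization} works in families \cite{Cos}. Let $\bar\psi_i$ be the cotangent classes of the resulting curve. The \emph{relative ancestor potential} $\cA^\tau_Y$ is defined by inserting $a_i(-\bar\psi_i)$ at the first $m$ points and $\tau$ at the others, and summing over $k$ and all curve classes with weights $Q^d/k!$. We put $\cA_Y=\cA^0_Y$.
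\end{defn}

\begin{defn}\label{def:action}
Let $R:H\ps z\to H'\ps z$ be an isometry and let $\cA$ be a tame potential on $H$. The potential $R\cA$ on $H'$ is the usual sum over connected graphs, weighted by their automorphisms. The vertices carry $\cA$, the legs carry $R^{-1}a_i$, and the edges carry
\begin{equation}\label{eq:edge}
\frac{(R^{-1}(z)\otimes R^{-1}(w))\Omega'-\Omega}{z+w}.
\end{equation}
For $v\in H\ps z$, the potential $\cA|_v$ is obtained by adding $k\geq0$ insertions of $z(v-1)$ with weight $1/k!$, whenever this converges.
\end{defn}

For fixed $g$, $m$ and level the graph sum is finite, and $R\cA$ is tame. In the language of \cite{Gi1}, a potential is the germ at $z\cdot1$ of a function $\exp\sum\hbar^{g-1}\langle t,\dots,t\rangle_g/m!$ of $z+t$, up to a constant factor. Then $\cA|_v$ is its germ at $zv$, and $R\cA$ is the germ of $\widehat R\cA$ at $zR1$. In particular $R_1(R_2\cA)=(R_1R_2)\cA$, and block diagonal isometries preserve direct sums of potentials.

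Relative ancestors have the following properties.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} In the range where $\bar\psi_i$ is defined, a descendant insertion $a(z)$ can be replaced by the ancestor insertion $[M_Y(\tau)^{-1}a]_+$. This remains true in the presence of classes pulled back from the stack of $A$-stabilized curves.
\item\label{A2} Up to a constant factor, the descendant potential is $\cD_Y=\widehat{M_Y(\tau)}\cA^\tau_Y$.
\item\label{A3} Adding $u+h\in H^0\oplus H^2$ to $\tau$ replaces $Q^d$ by $e^{h\cdot d}Q^d$ in $\cA_Y^\tau$ and in $M_Y(\tau)$, and multiplies the latter by $e^{(u+h)/z}$. For a scalar $\kappa$, the correlators of $\cA_Y^\tau|_{\kappa v}$ are $\kappa^{2-2g-m}$ times those of $\cA_Y^\tau|_v$.
\end{enumerate}
For $A=0$, \ref{A1} and \ref{A2} are the comparison theorems of \cite{KoM} and \cite[Appendix 2]{CG}. Their proof uses only that $\psi_i-\bar\psi_i$ is the virtual divisor where the $i$th point lies on a contracted subcurve. In our setting that subcurve has genus zero and level zero, and its other marked points are forgotten points. This is why $M_Y$ replaces $\mathbf M_Y$, and nothing else changes. Property \ref{A3} consists of the string, divisor and dilaton equations.

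\begin{lemma}\label{lem:tame}
Suppose that $T$ acts on $Y$ and that $A$ has an equivariant lift with weight zero at every fixed point. Then the equivariant potential $\cA_Y$ is tame.
\end{lemma}
\begin{proof}
The operator $A\cup$ is nilpotent. By (\ref{eq:qde}) it commutes with $M_Y$. Let $L_a$ be the level $a$ part of $L=M_Y^{-1}\mathbf M_Y(0)$, and let $C_a$ be the level $a$ part of quantum multiplication by $A$. Then $L_0=1$, and (\ref{eq:qde}) gives
\[
(az+\mathrm{ad}(A\cup))L_a=\sum_{b<a}L_bC_{a-b}.
\]
So each $L_a$ is a polynomial in $z^{-1}$. By \ref{A2}, $\cA_Y$ is $\widehat L$ applied to the usual ancestor potential. Thus for $2g-2+m>0$ its correlators are usual ancestor correlators with insertions $[L^{-1}a_i]_+$. For $g=0$ and $m\le2$ they are coefficients of $zL1$ and $((L\otimes L)\Omega-\Omega)/(z+w)$. Since the usual ancestor classes come from $\Mbar_{g,m}$, the lemma follows.
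\end{proof}

\section{Localization in All Genera}\label{sec:loc}

Throughout this section $W$ is a smooth projective $T$-variety with a nef divisor $A$ as in Lemma \ref{lem:tame}. Orbit closures then have level zero. We write $\tQ^\beta$ for the Novikov variables of $W$ and put $\cR=\C[\lambda^{\pm1}]\ps{\tQ}$. Each fixed component $i_F:F\to W$ carries the Gromov--Witten theory twisted by the inverse equivariant Euler class of its normal bundle $\nu_F$, with pairing $\int_Fab/e_T(\nu_F)$. We denote this theory by a superscript $tw$. Each coefficient of $M_W$ is a rational function of $z$, which we expand at $z=0$.

\begin{prop}\label{prop:loc}
There are classes $\sigma_F\in H^*(F)\otimes\cR$ and an isometry
\[
\Phi=\bigoplus_F\Phi_F:H_T^*(W)\otimes_{\C[\lambda]}\cR\ps z\to\bigoplus_FH^*(F)\otimes\cR\ps z,
\]
homogeneous and of level zero, with $\sigma_F\equiv0$ and $\Phi_F\equiv i_F^*$ modulo $\tQ$, such that
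\[
i_F^*M_W=M_F^{tw}(\sigma_F)\Phi_F,\qquad \Phi\cA_W=\bigoplus_F\cA_F^{tw,\sigma_F}\big|_{\Phi_F1}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: fixed loci.} Take a $T$-fixed stable map with at least one marked point. Call a one dimensional connected component of the preimage of $W^T$ a \emph{vertex}. Every irreducible component outside the vertices is a rational curve covering an orbit closure, and its special points lie over the two fixed points. So these components form \emph{chains}, which are fixed points of $\Mbar_{0,1}(W)$ or $\Mbar_{0,2}(W)$. A node joining a chain to a vertex has a smoothing parameter of non-zero weight, so it persists under fixed deformations. The fixed locus is therefore a disjoint union of finite quotients of fiber products of spaces $\Mbar_{g,m}(F)$ and spaces of chains. We will not need to describe the latter.

By the normalization sequence, the obstruction theory is the sum of those of the pieces, corrected at each such node by $TW$ and by the smoothing parameter. Hence in the virtual localization formula \cite{GP}, a vertex contributes the twisted virtual class of $F$, a chain contributes its own localization term, and a node contributes
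\begin{equation}\label{eq:node}
\sum\phi_\alpha\otimes\frac{e_T(\nu_F)\phi^\alpha}{z-\psi'}.
\end{equation}
Here $\phi_\alpha,\phi^\alpha$ are dual for the untwisted pairing on $F$, $z$ stands for $-\psi$ on the vertex, and $\psi'$ is the cotangent class on the chain. As $\psi'$ has non-zero weight, (\ref{eq:node}) is a power series in $z$.

\emph{Step 2: genus zero.} Consider fixed curves of genus zero and level zero with one or two \emph{open nodes}. These are ends of chains at which the factor (\ref{eq:node}) is inserted but no vertex is attached. Let $t_F(z)$ be the total contribution of those with one open node on $F$ and no marked point. Let $k_F(a)(z)$ be $i_F^*a$ plus the contribution of those with one open node on $F$ and one marked point carrying $a$. Let $e_{FF'}(z,w)$ be the contribution of those with open nodes on $F$ and $F'$ and no marked point. Apply \ref{G1} to $t_F$ to get $\sigma_F$ and $\bar t_F$. Write $M_F=M^{tw}_F(\sigma_F)$, and define
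\[
\Phi_Fa=[M_F^{-1}k_F(a)]_+,\qquad \bar e_{FF'}=[(M_F^{-1}(z)\otimes M_{F'}^{-1}(w))e_{FF'}]_+ .
\]
Now localize the one and two point functions of $W$ with insertions $i_{F*}\phi^\alpha/(z-\psi)$. If such a marked point is the end of a chain, it contributes exactly an open node. If it lies on a vertex, it contributes a twisted correlator of $F$ in the background $t_F$. So \ref{G1}--\ref{G3} give
\begin{gather*}
z\,i_F^*M_W1=M_F(z+\bar t_F),\qquad i_F^*M_Wa=M_F\Phi_Fa,\\
\frac{(i_F^*M_W\otimes i_{F'}^*M_W)\Omega_W}{z+w}=(M_F\otimes M_{F'})\Big(\frac{\delta_{FF'}\Omega_F}{z+w}+\bar e_{FF'}\Big).
\end{gather*}
The second identity is our first claim, and it shows that $\Phi$ is an isometry. Substituting it into the other two gives $\bar t_F=z(\Phi_F1-1)$, and shows that $\bar e$ is the bivector (\ref{eq:edge}) for $R=\Phi^{-1}$.

\emph{Step 3: all genera.} Localize a correlator of $\cA_W$. Chains are contracted by $A$-stabilization. Group the fixed loci according to the graph formed by the vertices which are not entirely contracted. What remains consists of the curves of Step 2. So each surviving vertex receives descendant insertions $k_F(a)$ on its legs, $e_{FF'}$ on its edges, and any number of insertions $t_F$. The class $\bar\psi_i$ restricts to the cotangent class of the corresponding leg on the $A$-stabilization of the vertex, with the $t_F$ points forgotten.

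Write $t_F=\sigma_F+(t_F-\sigma_F)$ and apply \ref{A1}, forgetting only the $\sigma_F$ points. The insertions become the ancestor insertions $\Phi_Fa$, $\bar e_{FF'}$ and $\bar t_F$. It makes no difference to $\bar\psi_i$ whether the $\bar t_F$ points are forgotten as well. Indeed, the difference is supported where the leg and $j\geq1$ such points lie on a contracted subcurve, which moves in $\Mbar_{0,j+2}$, and the $j$ factors of $z$ dividing the $\bar t_F$ vanish there. We conclude that $\cA_W$ is $\Phi^{-1}$ applied to $\bigoplus_F\cA^{tw,\sigma_F}_F|_{\Phi_F1}$. All sums are finite at each order in $\tQ$.
\end{proof}

We also need the shift operator of \cite[Definitions 3.9 and 3.13, Theorem 3.14]{Ir1}, reduced to level zero. Let $F_+$ be the fixed component whose normal weights are all positive. Let $\beta_F$ be the effective class whose pairing with an equivariant line bundle is its weight at $F_+$ minus its weight at $F$. Let $\rho_j$ be the equivariant Chern roots of $\nu_F$ and let $w_j$ be their weights.

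\begin{prop}[\cite{Ir1}]\label{prop:shift}
There is a $\C[z]\ps{\tQ}$-linear operator $\bS$ on $H^*_T(W)[z]\ps{\tQ}$ with $\bS\lambda=(\lambda-z)\bS$ and
\[
i_F^*M_W\bS=\tQ^{\beta_F}\prod_j\frac{\prod_{k\leq0}(\rho_j+kz)}{\prod_{k\leq-w_j}(\rho_j+kz)}\;e^{-z\partial_\lambda}\,i_F^*M_W .
\]
\end{prop}

The product here is a unit in $H^*(F)[\lambda^{\pm1}]\ps z$, and $\Phi\bS\Phi^{-1}$ has no pole in $z$. Together with Proposition \ref{prop:loc} this gives:

\begin{corollary}\label{cor:blocks}
$\Phi\bS\Phi^{-1}$ is block diagonal. At $z=0$, its $F$ block is $\tQ^{\beta_F}$ times an invertible matrix over $\cR$.
\end{corollary}

\section{A Cobordism Between Minimal Models}\label{sec:cob}

\subsection{Constructing the Cobordism.}
Let $U$ be a common open subset of $X$ and $X'$ whose complements have codimension at least $2$. Let $L,L'$ be line bundles representing $\omega,\omega'$, extended to both varieties, and put $\rho=\omega-\omega'$.

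\begin{prop}\label{prop:cob}
There is a smooth projective $T$-variety $W$ with the following properties.
\begin{enumerate}
\item $W$ contains the total spaces of $L-L'$ over $X$ and of $L'-L$ over $X'$ as invariant open sets, with fiber weights $1$ and $-1$. Over $U$ they glue to $\PP(L\oplus L')$. We write $i,i'$ for the zero sections and $\ell$ for the class of a fiber.
\item There is an ample rational class $\xi$ with $i^*\xi=\omega$, $i'^*\xi=\omega'$ and $\xi\cdot\ell=1$.
\item Near each point of $W$, one of the rational maps $W\dashrightarrow X$, $W\dashrightarrow X'$ is regular.
\end{enumerate}
\end{prop}
\begin{proof}
Call the two total spaces $W^+$ and $W^-$. Sections of $aL+bL'$ over $U$ extend to both $X$ and $X'$. So the linear system $\bigoplus_{a+b=m}H^0(U,aL+bL')$, with $a,b\geq0$, maps $W^+$ and $W^-$ equivariantly to a projective space. For large $m$, the bundle $mL$ is very ample on $X$ and $(m-1)L+L'$ is globally generated on $X$. Hence $W^+$ is embedded as a closed subvariety of the open set where some coordinate with $b=0$ is non-zero. The same holds for $W^-$ with $a=0$. The two images have the same closure, in which both are open.

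Resolve this closure equivariantly. The base ideals $\mathfrak b$ and $\mathfrak b'$ of the rational maps to $X$ and $X'$ are invariant, and they are trivial on $W^+$ and $W^-$ respectively. Principalize $\mathfrak b+\mathfrak b'$ equivariantly. Neither operation changes $W^+\cup W^-$. At each point of the result, one of $\mathfrak b,\mathfrak b'$ equals the invertible ideal $\mathfrak b+\mathfrak b'$, which gives (3). For (2), subtract small multiples of the exceptional divisors from the pullback of $\frac1m\cO(1)$.
\end{proof}

Let $\beta\mapsto\bar\beta\in N$ be the map on $N_1(W)$ dual to pullback of divisors along $W\dashrightarrow X$. Then $\overline{i_*d}=d$ and $\bar\ell=0$. Intersecting with divisors on $\PP(L\oplus L')$ shows that
\begin{equation}\label{eq:ends}
i_*d-i'_*d=(\rho\cdot d)\ell .
\end{equation}
The divisors $K_X$ and $f^*H_B$ have the same pullbacks to a common resolution as their counterparts on $X'$. By (3), their pullbacks to $W$ are locally pullbacks along invariant morphisms. So they have weight zero at all fixed points, and their nef combinations stay nef on $W$. Also $W$ maps to $B$. It follows that $A$ pulls back to a divisor as in Lemma \ref{lem:tame}, and that the statements on levels in Subsection \ref{sub:notation} hold for the classes $\bar\beta$ with $\beta$ effective.

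We have $F_+=X$ and $\beta_{X'}=\ell$. The weight of $\xi$ is extremal only along $X$ and $X'$, so
\begin{equation}\label{eq:moment}
0<\xi\cdot\beta_F<1\qquad\text{for } F\neq X,X'.
\end{equation}

\subsection{The Two Ends.}
We describe the summand of $X$ in Proposition \ref{prop:loc}. Define $x,y\in\cR$ by
\[
y-x=\lambda,\qquad xy=\tQ^\ell,\qquad x\equiv0\bmod\tQ .
\]
Let $\iota:\PP^1\to W$ be the fiber over a point of $U$. The next lemma is the main place where minimality is used.

\begin{lemma}\label{lem:low}
We have $\iota^*M_W=M_{\PP^1}\iota^*$. Modulo $H^{\geq3}(X)$, we have $M_X(\tau)\equiv e^{\tau/z}$ and
\[
i^*M_W1\equiv J(\lambda+\rho),\qquad J(\lambda):=\sum_{k\geq0}\frac{\tQ^{k\ell}}{k!\,z^k\prod_{j=1}^k(\lambda+jz)} .
\]
\end{lemma}
\begin{proof}
Let $\alpha\in H^{j}(X)$ with $j\geq2n-2$, and let $d\neq0$ be effective of level zero. Then $K_X\cdot d=0$, so $\Mbar_{0,1}(X,d)$ has virtual dimension $n-2$, and $\mathrm{ev}_1^*\alpha$ kills its virtual class. By flat pullback it kills the virtual class of every $\Mbar_{0,m}(X,d)$. This gives the claim about $M_X(\tau)$. The same vanishing holds on $X'$.

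Now localize a level zero invariant of $W$ with an insertion $i_*\alpha/(z-\psi)$. We have $H^j(X)=H^j_c(U)=H^j(X')$, so we may take $\alpha$ to have compact support in $U$. If $\alpha$ is evaluated on a vertex, then either the contribution vanishes or the vertex is a constant map. In the second case $\alpha$ can be moved to any other special point of the vertex. A chain with one end in $U\subset X$ or $U\subset X'$ stays in the fiber over that point of $U$, so $\alpha$ can also be moved along chains. Moving $\alpha$ through the whole curve, we see that only maps into the fibers of $\PP(L\oplus L')\to U$ contribute. The invariant therefore equals the corresponding invariant of this $\PP^1$-bundle in a fiber class. The same holds for $i'_*\alpha$. Taking $\alpha$ to be a point class gives the first claim. The last follows from Givental's formula $J(\lambda)$ for the restriction of $M_{\PP^1}1$ to the fixed point of weight $\lambda$.
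\end{proof}

Let $P_X$ be the projector $\Phi^{-1}\mathrm{pr}_X\Phi$. Let $\partial_\eta$, for $\eta\in N^1(W)$, be the usual derivations of $\cR$, which fix $\lambda$.

\begin{prop}\label{prop:end}
Give $X$ the Novikov variables $Q^d=\tQ^{i_*d}y^{-\rho\cdot d}$. There are a class $\tau\in H^{\geq4}(X)\otimes\cR$ of total degree $2$ and a degree preserving isomorphism $\Psi:\mathrm{Im}\,P_X\to H^*(X)\otimes\cR\ps z$, both of level zero, with the following properties. We extend $\Psi$ by zero on $\ker P_X$.
\begin{enumerate}
\item\label{end1} The $H^0$ component $c$ of $\Psi1$ is $1+O(z)$.
\item\label{end2} If $H^*(X)$ has the pairing $(x+y)^{-1}\int_Xab$, then $\Psi\oplus\bigoplus_{F\neq X}\Phi_F$ is an isometry. It takes $\cA_W$ to a direct sum whose first summand is $(x+y)^{g-1}\cA_X^\tau|_{\Psi1}$.
\item\label{end3} Let $\tPsi=c^{-1}\Psi$ and let $\chi$ be its $H^0$ component. Then $\iota^*P_Xa=\chi(a)\,\iota^*P_X1$.
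\item\label{end4} Let $\nabla$ be the connection (\ref{eq:qde}) of $X$ at $\tau$. For each equivariant divisor class $\eta$ on $W$, the map $\tPsi$ takes $\partial_\eta+z^{-1}\eta\,\star$ to $\nabla_{\partial_\eta}$ plus a scalar. It takes $\bS$ to $\mu\exp(-z\nabla_{\partial_\lambda})$, where $\mu=y+O(z)$ is a scalar.
\end{enumerate}
\end{prop}

\begin{proof}
With $B_{2k}$ the Bernoulli numbers, put
\[
\log\Delta=\frac{(\lambda+\rho)\log(1+\rho/\lambda)-\rho}z+\frac12\log(1+\rho/\lambda)+\sum_{k\geq1}\frac{B_{2k}}{2k(2k-1)}\Big(\frac z{\lambda+\rho}\Big)^{2k-1}.
\]
The quantum Riemann--Roch theorem \cite[Theorem 1]{CG} says that $\cD_X^{tw}$ is $\widehat\Delta\cD_X$ up to a constant factor. Here $Q^d=\tQ^{i_*d}\lambda^{-\rho\cdot d}$, the genus $g$ part is multiplied by $\lambda^{g-1}$, and the pairing is multiplied by $\lambda^{-1}$. In genus zero this gives a factorization $M_X^{tw}(\sigma)=\Delta M_X(\hat\tau)\Upsilon$, where $\hat\tau$ depends on $\sigma$ and $\Upsilon$ is an invertible power series in $z$. All four operators are the identity modulo $(\lambda^{-1},\sigma,Q)$, and are Laurent polynomials in $z$ at each order in these variables. On such operators quantization is a projective representation. So \ref{A2} gives $\Upsilon\cA_X^{tw,\sigma}=\lambda^{g-1}\cA_X^{\hat\tau}|_{\Upsilon1}$, as in \cite[Section 2]{CGT}. By homogeneity the coefficients are Laurent polynomials in $\lambda$, and we may substitute $\sigma=\sigma_X$. Put $\Psi_0=\Upsilon\Phi_X$. By Proposition \ref{prop:loc},
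\[
i^*M_W=\Delta M_X(\hat\tau)\Psi_0,
\]
and the summand of $X$ becomes $\lambda^{g-1}\cA_X^{\hat\tau}|_{\Psi_01}$.

The pole of $\log\Delta$ lies in $H^{\geq4}$. So Lemma \ref{lem:low} shows that $J(\lambda)=e^{u/z}(\kappa+O(z))$, where $u$ is the $H^0$ component of $\hat\tau$ and $\kappa$ is that of $\Psi_01|_{z=0}$. It also shows that the $H^2$ component of $\hat\tau$ is $\rho\,\partial_\lambda u$. With $D=\tQ^\ell\partial/\partial\tQ^\ell$ we have $zD(zD+\lambda)J=\tQ^\ell J$. The first two orders in $z$ give $Du=x$ and $(x+y)D\kappa+(Dx)\kappa=0$. Since $u\equiv0$ and $\kappa\equiv1$ modulo $\tQ$, we get
\[
u=2x-\lambda\log(y/\lambda),\qquad \partial_\lambda u=-\log(y/\lambda),\qquad\kappa^2=\lambda/(x+y).
\]
Let $\tau$ be the part of $\hat\tau$ in $H^{\geq4}$ and put $\Psi=\kappa^{-1}\Psi_0$. By \ref{A3}, removing the $H^2$ component of $\hat\tau$ changes the Novikov variables to $\tQ^{i_*d}y^{-\rho\cdot d}$. Parts (\ref{end1}) and (\ref{end2}) now follow from \ref{A3}, and we have
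\begin{equation}\label{eq:factor}
i^*M_W=C\,M_X(\tau)\tPsi,\qquad C=c\,\kappa\, e^{u/z}(\lambda/y)^{\rho/z}\Delta .
\end{equation}

The class $M_WP_Xa$ restricts to zero on $X'$. By (\ref{eq:factor}), its restriction to a point of $X$ is $\chi(a)$ times that of $M_WP_X1$. Since $\iota^*M_W=M_{\PP^1}\iota^*$, this proves (\ref{end3}).

For $\delta=\partial_\eta$ the class $\bar\delta$ is $\eta|_X-\rho\,\partial_\eta\log y$. Up to a scalar, $C^{-1}(\partial_\eta+z^{-1}i^*\eta)C$ equals $\delta+z^{-1}\bar\delta$. So the first claim of (\ref{end4}) follows from (\ref{eq:qde}) and (\ref{eq:factor}). For the second, put $k=\lambda^{1/2}e^{(\lambda\log\lambda-\lambda)/z}$. Up to a constant, $\Pi=k\lambda^{\rho/z}\Delta$ is Stirling's expansion of $z^{v/z}\Gamma(1+v/z)$ at $v=\lambda+\rho$. Hence the operator $(\lambda+\rho)e^{-z\partial_\lambda}$ of Proposition \ref{prop:shift} equals $\Pi e^{-z\partial_\lambda}\Pi^{-1}$. We have $C=h\Pi y^{-\rho/z}$ for the scalar $h=c\kappa e^{u/z}/k$. Therefore
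\[
C^{-1}(\lambda+\rho)e^{-z\partial_\lambda}C=\frac{h(\lambda-z)}{h(\lambda)}\exp\big(-z\partial_\lambda+\rho\,\partial_\lambda\log y\big).
\]
For $\delta=\partial_\lambda$ we have $\bar\delta=-\rho\,\partial_\lambda\log y$. So conjugation by $M_X(\tau)$ turns the exponential into $\exp(-z\nabla_{\partial_\lambda})$. At $z=0$ the scalar factor is $\exp(-\partial_\lambda u+\log\lambda)=y$.
\end{proof}

Reversing the action replaces $(X,\lambda,\rho,x,y,\bS)$ by $(X',-\lambda,-\rho,y,x,\tQ^\ell\bS^{-1})$. So Proposition \ref{prop:end} has a counterpart for $X'$, giving $P_{X'}$, $\tau'$, $\Psi'$ and $\chi'$. There $x$ and $y$ satisfy the same two equations, but now $y\equiv0$ modulo $\tQ$. By (\ref{eq:ends}) the Novikov variables of $X'$ are again
\[
\tQ^{i'_*d}x^{\rho\cdot d}=\tQ^{i_*d}y^{-\rho\cdot d}.
\]
Also $\bS$ again becomes $\mu'\exp(-z\nabla_{\partial_\lambda})$, with $\mu'=\tQ^\ell/x+O(z)=y+O(z)$.

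\subsection{Changing Novikov Rings.}
Choose $d_x,d_y\in N_0$ with $\omega\cdot d_x=\omega'\cdot d_y=1$ and $\omega\cdot d_y=\omega'\cdot d_x=0$. Define $r:N_1(W)\to N$ by
\[
r(\beta)=\bar\beta+(\xi\cdot\beta-\omega\cdot\bar\beta)\,d_x+(\xi\cdot\beta-\omega'\cdot\bar\beta)\,d_y .
\]
Then $\omega\cdot r(\beta)=\omega'\cdot r(\beta)=\xi\cdot\beta$. Choose $\Gamma$ to contain $d_x$, $d_y$ and the image of $r$. Put $\K=\F[s^{\pm1}]$, and define $\K_\omega$ and $\K_{\omega'}$ similarly. Every non-zero homogeneous element of these rings is invertible. We specialize by
\begin{equation}\label{eq:sp}
x\mapsto s^{-1}Q^{d_x},\qquad y\mapsto s^{-1}Q^{d_y},\qquad\lambda\mapsto y-x,\qquad\tQ^\beta\mapsto Q^{r(\beta)}s^{K_W\cdot\beta-K_X\cdot\bar\beta}.
\end{equation}
This preserves degrees and levels. It sends $\tQ^\ell$ to $xy$ and $\tQ^{i_*d}y^{-\rho\cdot d}$ to $Q^d$. For both the $\omega$-adic and the $\omega'$-adic valuation, $\lambda$ has valuation $0$ and $\tQ^\beta$ has valuation $\xi\cdot\beta$. Since $\xi$ is ample, (\ref{eq:sp}) defines a homomorphism
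\[
\C[\lambda]\ps{\tQ}\to\K\ps{Q_+}.
\]
In particular $\bS$, the pairing, the level zero quantum product and $\cA_W$ are all defined over $\K$.

The element $\lambda$ becomes invertible in $\Lambda^\omega[s^{\pm1}]$, so the homomorphism extends to $\cR\to\K_\omega\ps{Q_+}$. Here $x$ has positive valuation, as in Proposition \ref{prop:end}. It also extends to $\cR\to\K_{\omega'}\ps{Q_+}$, where $y$ has positive valuation. From now on we use the first extension for $X$ and the second for $X'$.

Finally we match derivations. Under (\ref{eq:sp}), $\partial_\lambda$ corresponds to $(x+y)^{-1}(\partial_{\omega'}-\partial_\omega)$, which we also call $\partial_\lambda$. Let $\delta$ be $s\partial_s$, or $\partial_\zeta$ for some $\zeta\in N^*$. Then $\delta-\delta(\lambda)\partial_\lambda$ corresponds to $\partial_\eta$, where $\eta\in N^1(W)_\Q$ is defined by $\delta\tQ^\beta=(\eta\cdot\beta)\tQ^\beta$.

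\section{The Common Summand}\label{sec:summand}

Everything in this section has level zero.

\subsection{The Eigenspace and its Connection.}

\begin{prop}\label{prop:summand}
There is a projector $P$ of $H_T^*(W)\otimes_{\C[\lambda]}\K\ps z$ which becomes $P_X$ over $\K_\omega$ and $P_{X'}$ over $\K_{\omega'}$. Its image $\cE$ has a connection $\nabla$, defined over $\K$, which $\tPsi$ identifies with the connection (\ref{eq:qde}) of $X$ at $\tau$ and $\tPsi'$ identifies with that of $X'$ at $\tau'$.
\end{prop}

\begin{proof}
Curves of level zero in $X$ have $K_X\cdot d=0$, and $\tau\in H^{\geq4}$. So $H^j\star_\tau H^k\subset H^{\geq j+k}$. Hence $z\nabla_{\partial_\lambda}$ is nilpotent modulo $z$. By Proposition \ref{prop:end}(\ref{end4}), the operator $\bS_0=\bS|_{z=0}$ has $y$ as its only eigenvalue on the summand of $X$. The $\omega$-adic valuation of $y$ is $0$. By Corollary \ref{cor:blocks} and (\ref{eq:moment}), the eigenvalues on all other summands have positive valuation. Similarly, over $\K_{\omega'}$ the only eigenvalue on the summand of $X'$ is $y$. It has valuation $1$, and all the other eigenvalues have valuation less than $1$. Therefore $P_X$ and $P_{X'}$ both reduce at $z=0$ to the projector $P_0$ onto the generalized $y$-eigenspace of $\bS_0$. This projector is defined over $\K$.

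A projector $\sum P_kz^k$ which commutes with $\bS$ is determined by $P_0$ through a recursion over $\K$. Indeed, idempotence determines the diagonal blocks of $P_k$. Commutation with $\bS$ expresses $[\bS_0,P_k]$ in terms of the $P_j$ with $j<k$ and their $\lambda$-derivatives. This determines the off-diagonal blocks, because the two blocks of $\bS_0$ have disjoint spectra. Both $P_X$ and $P_{X'}$ commute with $\bS$, so they come from one projector $P$ over $\K$.

By Proposition \ref{prop:end}(\ref{end3}), $\chi$ and $\chi'$ now come from one functional $\chi$ over $\K$. Let $\nabla$ be the connection of $X$ transported to $\cE$ over $\K_\omega$. Since $(\bar\delta+\delta\tau)\star_\tau$ raises degree, we have $\chi\nabla_\delta=\delta\chi$. Also $\chi(P1)=1$. These two facts determine the scalars in Proposition \ref{prop:end}(\ref{end4}), and give
\begin{gather*}
\nabla_{\partial_\eta}=\partial_\eta+z^{-1}\eta\star{}-\chi\big((\partial_\eta+z^{-1}\eta\,\star)P1\big),\\
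z\nabla_{\partial_\lambda}=-\log\big(\chi(\bS P1)^{-1}\bS\big).
\end{gather*}
The logarithm converges $z$-adically, because $z\nabla_{\partial_\lambda}$ is nilpotent modulo $z$. The right hand sides are defined over $\K$, and the same formulas hold for $X'$. Each of the derivations $s\partial_s$ and $\partial_\zeta$ is a $\K$-linear combination of $\partial_\lambda$ and some $\partial_\eta$, so we are done.
\end{proof}

\subsection{Removing the Bulk Deformation.}
We will use the Gram--Schmidt process in the following form. Suppose that the Gram matrix of a homogeneous basis differs from a given non-degenerate one by a factor $1+m$, with $m$ topologically nilpotent. Then changing the basis by $(1+m)^{-1/2}$ makes the two equal.

\begin{prop}\label{prop:limit}
There are $V$, $\nabla$, $R$ and $R'$ as in Theorem \ref{thm:main}, with $R\nabla^XR^{-1}=\nabla=R'\nabla^{X'}R'^{-1}$. There is also a degree preserving isometry $\Theta:\cE\to V\otimes\K\ps z$, for the pairing $(x+y)\int_W$ on $\cE$, such that $\Theta\Psi^{-1}$ and $\Theta\Psi'^{-1}$ are power series in $s$ with constant terms $R$ and $R'$.
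\end{prop}

\begin{proof}
By homogeneity, the $H^{2k}$ component of $\tau$ is a multiple of $s^{k-1}$. Hence $\tau\equiv0$ modulo $s$, and $S=M_X(0)^{-1}M_X(\tau)$ is a polynomial in $s$ and $z^{-1}$ with $S\equiv1$ modulo $s$. Likewise $\Psi1$ and $c$ are power series in $s$ with constant term $1$. By (\ref{eq:qde}), $S\tPsi$ identifies the extension of $\cE[z^{-1}]$ to $\K_\omega$ with $H^*(X;\F_\omega)[z^{\pm1}]\ls s$. It takes $\nabla_{s\partial_s}$ to $s\partial_s$ and $\nabla_{\partial_\zeta}$ to $\nabla^X_\zeta$.

Let $\cV\subset\cE[z^{-1}]$ be the kernel of $\nabla_{s\partial_s}$. It is finite dimensional over $\F$ in each degree. Applying any $\F$-linear map $\varphi:\F_\omega\to\F$ to coefficients commutes with $P$ and with $\nabla_{s\partial_s}$. So every $\varphi$ sends flat sections over $\F_\omega$ into $\cV$. It follows that
\[
\cV\otimes\F_\omega=H^*(X;\F_\omega)[z^{\pm1}],\qquad\cE[z^{-1}]=\cV\ls s .
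\]
Call an element of $\cE$ \emph{regular} if it lies in $\cV\ps s$. Let $\cV_+\subset\cV$ be the $\F[z]$-module of constant terms of regular elements. Over $\F_\omega$, since $S\equiv1$ and $c\equiv1$, an element $a$ is regular exactly when $\Psi a$ is a power series in $s$. In that case $a$ and $\Psi a$ have the same constant term. Applying the maps $\varphi$ to regular elements, we get
\begin{equation}\label{eq:lattice}
\cV_+\otimes\F_\omega=H^*(X;\F_\omega)[z].
\end{equation}
The definitions of $\cV$ and $\cV_+$ do not refer to $X$, so the same holds for $X'$.

The operators $\nabla_{\partial_\zeta}$ preserve $\cV$ by flatness. The element $P1$ is regular, and its constant term corresponds to $1$. For regular $a$ and $b$, Proposition \ref{prop:end}(\ref{end2}) shows that $(x+y)\int_Wa(-z)b(z)$ is a power series in $s$. Its constant term is the Poincar\'e pairing of the constant terms of $a$ and $b$, computed on either $X$ or $X'$. Thus $\cV_+$ has a connection, a vector $1$ and a pairing over $\F$, and they match those of both varieties.

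By Gram--Schmidt, $\cV_+$ has a homogeneous basis which contains $1$ and whose Gram matrix is independent of $z$. Let $V$ be its span, so that $\cV_+=V[z]$. Then (\ref{eq:lattice}) and its analogue for $X'$ define $R$ and $R'$. Lift this basis to regular homogeneous elements of $\cE$, and use Gram--Schmidt to remove the positive powers of $s$ from their Gram matrix. The images of these elements under $\Psi$ form a basis modulo $s$, so they form a basis of $\cE$. Let $\Theta$ be the resulting coordinate map.
\end{proof}

\section{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first construct $\cA$. The module $\ker P$ is orthogonal to $\cE$. By Gram--Schmidt it has a homogeneous basis over $\K\ps z$ whose Gram matrix is independent of $z$. Let $\Theta^\perp$ be the corresponding coordinate map. By Lemma \ref{lem:tame}, the potential $(\Theta\oplus\Theta^\perp)\cA_W$ is defined over $\K$. Restrict it to insertions from $V[z]$, multiply the genus $g$ part by $(x+y)^{1-g}$, and call the result $\cA(s)$.

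Over $\K_\omega$, the isometry $\Theta\oplus\Theta^\perp$ differs from the one in Proposition \ref{prop:end}(\ref{end2}) by a block diagonal isometry. Hence
\[
\cA(s)=(\Theta\Psi^{-1})\big(\cA_X^\tau|_{\Psi1}\big).
\]
For each coset of $\Gamma_0$, the correlators on the right are finite sums by the dimension axiom. We know that $\tau\equiv0$, $\Psi1\equiv1$ and $\Theta\Psi^{-1}\equiv R$ modulo $s$. So $\cA(s)$ has no negative powers of $s$, and its constant term is $R\cA_X$. The same argument over $\K_{\omega'}$ shows that its constant term is $R'\cA_{X'}$. Therefore $\cA=\cA(0)$ has coefficients in $\F$ and satisfies $R\cA_X=\cA=R'\cA_{X'}$. Together with Proposition \ref{prop:limit}, this proves the first part of the theorem.

We now deduce the statements on big quantum cohomology. Let $e_a$ be a homogeneous basis of $V$, with dual basis $e^a$, and put $t=\sum t^ae_a$. Using the correlators of $\cA$, define
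\[
\cJ(t)=z+t+\sum_{k,a}\frac1{k!}\Big\langle\frac{e^a}{z-\bar\psi},t,\dots,t\Big\rangle_0e_a,
\]
with $k$ copies of $t$. This series is defined over $\F\ps{Q_+,t}$. In genus zero, Givental's action is the linear action on Lagrangian cones. So by \ref{A2}, $\cJ(t)$ lies on $RM_X^{-1}\mathcal L_X$, where $\mathcal L_X$ is the cone of $X$. Recall \cite{Gi2} that $\mathcal L_X$ is swept out by the spaces $z\mathbf M_X(\tau)H^*(X)[z]$, and that its tangent space along such a space is $\mathbf M_X(\tau)H^*(X)[z]$. Hence
\[
\cJ(t)=z\,I\,w,\qquad I:=RM_X^{-1}\mathbf M_X(\tau(t)),
\]
for some $\tau(t)\equiv0$ and $w\equiv1$ modulo $(Q_+,t)$, with $w$ polynomial in $z$ at each order. By (\ref{eq:qde}),
\begin{equation}\label{eq:dJ}
\partial_a\cJ=I\,(z\partial_a+\partial_a\tau\,\star)\,w,
\end{equation}
where $\star$ is now the full product at $\tau(t)$. Modulo $(Q_+,t)$ we have $I=R$ and $\partial_a\cJ=e_a$. It follows that the $\partial_a\cJ$ form a basis of the image of $I$, and that $t\mapsto\tau(t)$ is invertible.

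Let $\mathcal Z$ be the $\F[z]\ps{Q_+,t}$-module spanned by the $\partial_a\cJ$. Over $\F_\omega$, the map $I$ identifies the pullback of the big quantum $D$-module of $X$ with $\mathcal Z$, equipped with the operators $z\partial_a$ and $z\nabla_\eta$ and the pairing of $V$. This identification preserves degrees. Since $\partial_a\cJ=e_a+O(z^{-1})$, the coordinates of an element of $\mathcal Z$ can be read off from its polynomial part. So the matrices of these operators are defined over $\F$. In particular $z\partial_a\partial_b\cJ=\sum_k c_{ab}^k\partial_k\cJ$ with $c_{ab}^k\in\F\ps{Q_+,t}$. Let $Z=V\ps{Q_+,t}$, with these structure constants. Differentiate (\ref{eq:dJ}), apply $I^{-1}$ and set $z=0$. This gives
\[
\partial_a\tau\star\partial_b\tau\star w|_{z=0}=\sum_kc_{ab}^k\,\partial_k\tau\star w|_{z=0}.
\]
As $w|_{z=0}$ is a unit, $e_a\mapsto\partial_a\tau$ is an isomorphism of algebras. Neither $Z$ nor $\mathcal Z$ refers to $X$, so the same argument applies to $X'$.
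\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cy}]
Take $B$ to be a point. Then $A$ is numerically trivial and there are no variables $Q_+$. So this is the last part of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flop}]
Apply Theorem \ref{thm:main} with one dummy vector $\epsilon$, where $\omega\cdot\epsilon=\omega'\cdot\epsilon=1$ and $p\cdot\epsilon=0$. After enlarging $\Gamma$, we can assume that $\Gamma_0=\frac1m(\Z\gamma\oplus\Z\epsilon)$ and that every coset has a representative $d\in N_1(X)_\Q$ with $p\cdot d=0$. We use these representatives, so that $\partial_p$ acts on coefficients as $q\partial_q$. Let $\partial$ be the derivation $Q^\epsilon\partial/\partial Q^\epsilon$. Since $\omega\cdot\gamma>0>\omega'\cdot\gamma$, the field $\F$ embeds in $\C(q^{1/m})\ls{Q^{\epsilon/m}}$. So the constants of $\partial$ in $\F$ are $\C(q^{1/m})$.

\emph{Step 1: an algebraic potential.} Identify $H^*(X')$ with $H=H^*(X)$ as a graded space with pairing and unit. Over a finite extension $\F_1$ of $\F$ we can also identify $V$ with $H\otimes\F_1$. The constants $k_1$ of $\F_1$ are finite over $\C(q)$. Let $G$ be the linear algebraic group of degree preserving isometries of $H[z]$ which fix $1$. Consider the list
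\[
\fa=(\cA,v_0,v_1,\dots),\qquad v_j=\nabla_p^j1,
\]
and the analogous lists $\fa_X$ and $\fa_{X'}$. The group $G$ acts by polynomial formulas on the affine space of all such homogeneous lists. This space is therefore an inverse limit of finite dimensional affine $G$-varieties $\mathcal Y_j$. The lists $\fa$ and $\fa_X$ are conjugate over an extension of $\F_\omega$, and $\partial\fa_X=0$. So the ideal of the orbit $G\fa$ is stable under $\partial$, and hence is generated over $k_1$. The image $O_j$ of the orbit in $\mathcal Y_j$ is the open orbit in its closure, so it is defined over $k_1$ too. The stabilizers decrease with $j$, so $O_{j+1}\to O_j$ is an isomorphism for large $j$. It follows that the orbit contains a list $\fa^\flat$ defined over a finite extension $k$ of $k_1$.

By the Nullstellensatz, $\fa^\flat$ is conjugate to $\fa_X$ over the field of Puiseux series at $0$, and to $\fa_{X'}$ over the field of Puiseux series at $\infty$. After enlarging $k$, we get places of $k$ above $0$ and $\infty$, with completions $k_0$ and $k_\infty$, and elements $R_0\in G(k_0)$ and $R_\infty\in G(k_\infty)$ such that $R_0\fa_X=\fa^\flat=R_\infty\fa_{X'}$.

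\emph{Step 2: an algebraic connection.} Let $\mathfrak g$ be the finite dimensional Lie algebra of degree zero infinitesimal isometries of $H[z^{\pm1}]$. Let $\mathfrak B$ be the affine space, defined over $k$, of those $C\in\mathfrak g$ which satisfy
\[
(q\partial_q+\widehat C)\cA^\flat=0,\qquad(q\partial_q+C)v_j^\flat=v^\flat_{j+1}\quad(j\geq0),
\]
where terms without insertions are ignored. The divisor equation says that $(\partial_p+\widehat{p/z})\cD_X=0$. By \ref{A2} and (\ref{eq:qde}), this means that $\nabla^X_p$ satisfies the equations above for $\fa_X$. So $R_0\nabla_p^XR_0^{-1}$ gives a $k_0$-point of $\mathfrak B$, and $X'$ gives a $k_\infty$-point.

Let $\mathfrak s$ be the space of differences of points of $\mathfrak B$. An element of $\mathfrak s$ kills $1$ and is tangent to the level zero Lagrangian cone of $\cA^\flat$. It therefore preserves the tangent space $H[z]$ at the point $z\cdot1$. So $\mathfrak s$ is the Lie algebra of the stabilizer of $\fa^\flat$ in $G$. The defining equations also show that $[q\partial_q+C,\mathfrak s]\subset\mathfrak s$ for $C\in\mathfrak B$.

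By weak approximation, choose $C\in\mathfrak B(k)$ close to both local points. Then
\[
R_0^{-1}(q\partial_q+C)R_0=\nabla^X_p+b,
\]
where $b$ lies in the Lie algebra $\mathfrak s_X$ of the stabilizer of $\fa_X$ and vanishes at $q=0$. Filter $\mathfrak s_X$ by the order of vanishing at $q=0$. On the graded piece of order $j>0$, the operator $\mathrm{ad}\,\nabla^X_p$ acts as $j+\mathrm{ad}(p/z)$, which is invertible. So $b$ can be removed, order by order, by exponentials of elements of $\mathfrak s_X$. After multiplying $R_0$ by an element of the stabilizer, we may therefore assume that $R_0\nabla^X_pR_0^{-1}=q\partial_q+C$. We do the same for $R_\infty$.

\emph{Step 3: convergence.} By (\ref{eq:qde}), $Y_0=R_0M_X^{-1}$ is a formal gauge transformation from $q\partial_q+p/z$ to $q\partial_q+C$. By homogeneity these are finite systems of differential equations. So $q\partial_q+C$ has a regular singularity at our place above $0$, and $Y_0$ converges. The factorization $Y_0=R_0M_X^{-1}$, with $R_0\in G$ and $M_X=1+O(z^{-1})$, is unique and is found by linear algebra. So the entries of $R_0$ and $M_X$ are rational functions of those of $Y_0$. Hence $M_X$ and the coefficients of $\cA_X=R_0^{-1}\cA^\flat$ converge, and they continue meromorphically wherever $Y_0$ continues. The same holds for $X'$, with $Y_\infty=R_\infty M_{X'}^{-1}$.

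On the curve with function field $k$, join the two places by a path avoiding the other zeros and poles of $q$, the poles of $C$ and the branch points. Both $Y_0q^{-p/z}$ and $Y_\infty q^{-p/z}$ are fundamental solutions of $q\partial_q+C$. So they continue along this path, and $Y_0q^{-p/z}=Y_\infty q^{-p/z}\mathbb U$ for a constant $\mathbb U$. The operator $R(q)$ in the statement is then $R_\infty^{-1}R_0$, which has the required properties.
\end{proof}

\section{Appendix A: The Abuaf Flop.}

Here we justify the claims of Subsection \ref{sub:example}. Let $x_1,x_2$ be the Chern roots of $S^*$ and put $h=x_1+x_2$. The variety $Y$ is a hyperplane section of $Gr(2,4)$, and all curves in the classes $d\gamma$ lie in $Y$. By \cite{Webb}, the $I$-function of this local geometry is
\[
I=\sum_{d_1,d_2\geq0}(-q)^d\,\frac{x_1-x_2+(d_1-d_2)z}{x_1-x_2}\prod_{j=1}^d(h+jz)\prod_{i=1}^2\frac{\prod_{j=0}^{d+d_i-1}(-h-x_i-jz)}{\prod_{j=1}^{d_i}(x_i+jz)^4},
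\]
where $d=d_1+d_2$. The terms with $d>0$ are divisible by $e(E)=(h+x_1)(h+x_2)$, which is non-zero in $H^4(Y)$. So
\[
I=1+z^{-2}e(E)\sum_{d\geq1}a_dq^d+O(z^{-3})
\]
for some numbers $a_d$. The mirror map is therefore trivial, and the mirror theorem \cite{CFK} gives $I=(M_X1)|_Y$. Hence $a_d=\langle\alpha\rangle_{0,1,d\gamma}$, and the left side of (\ref{eq:apery}) is $\sum d^2a_dq^d$.

To compute $a_d$, divide by $e(E)$, put $z=1$ and $x_1=-x_2=\epsilon/2$, and let $\epsilon\to0$. Each term has only a simple pole in $\epsilon$. So we may replace $(x_i+j)^4$ by $(x_i+j)^2((x_i+j)^2-\epsilon^2/4)$. With $a=\epsilon-d$, $b=\epsilon/2-d$ and $e=d+\epsilon/2$, the sum over $d_1$ becomes
\[
\frac a\epsilon\cdot\frac{(1+\epsilon/2)_{d-1}(1-\epsilon/2)_{2d-1}}{(1-\epsilon)_d(1-\epsilon/2)_d^2}\cdot
{}_6F_5\Big(\begin{matrix}a,\,1+a/2,\,b,\,b,\,-d,\,e\\ a/2,\,1+a-b,\,1+a-b,\,1+a+d,\,1+a-e\end{matrix};-1\Big).
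\]
By Whipple's transformation \cite[Section 4.4]{Bailey}, the ${}_6F_5$ equals
\[
\frac{(1+a)_d}{(1+a-e)_d}\;{}_3F_2(1+a-2b,-d,e;\,1+a-b,1+a-b;\,1).
\]
Letting $\epsilon\to0$, we get $d^2a_d={}_3F_2(-d,d,d+1;1,1;1)$. The first values are $-1,7,-55$.

The coefficients $b_d$ of $\varpi$ are Ap\'ery's numbers for $\zeta(2)$, which also satisfy $(-1)^db_d={}_3F_2(-d,d+1,d+1;1,1;1)$. Put $t_k=(-d)_k(d)_k^2/k!^3$. Then
\[
5d^2a_d-2(-1)^db_d-(-1)^{d-1}b_{d-1}=\frac2{d^2}\sum_k(d^2+dk-k^2)\,t_k=-\frac2{d^3}\sum_k\big((k+1)^3t_{k+1}-k^3t_k\big)=0 .
\]
This proves (\ref{eq:apery}).

By \cite{Beukers} and \cite[case D]{Zagier}, there is a Hauptmodul $t(\tau)$ for $\Gamma_1(5)$, with its zero at the cusp $i\infty$ and its pole at another cusp, such that $\varpi(t(\tau))$ is a modular form of weight one. A path from $t=0$ to $t=\infty$ lifts to a path in the upper half plane from $i\infty$ to a rational cusp. The parabolic generator fixing that cusp has a non-zero lower left entry. It therefore multiplies $\varpi(t(\tau))$ by a non-constant linear function of $\tau$. So no branch of $\varpi$, and hence no branch of (\ref{eq:apery}), is single valued near $\infty$.

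\end{document}
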